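\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\MA}{MA}

\title{How many simplices does a real algebraic set need?}
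\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X\subset\R^n$ be a semialgebraic set described by $s$ polynomials of degree at most $d$, with $n$ fixed. Its Betti numbers are known to be $O((sd)^n)$. We prove that the same bound governs its whole homotopy type. More precisely, there is a pair of simplicial complexes $K\subset L$ with $O((sd)^n)$ simplices such that $X$ is a homotopy retract of both and is the homotopy image of the inclusion. Such a pair determines $X$ up to homotopy equivalence. We also show that the fundamental group of $X$ has a presentation of length $O((sd)^n)$. Both estimates are of optimal order, and neither involves a condition number.

These results give lower bounds for the degree of a smooth hypersurface in terms of its homotopy type. They rest on a cutting theorem: a polynomial of degree $O(d)$ suffices to cut a definite proportion of the complement of a hypersurface of degree $d$ into null-homotopic pieces.
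\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{A Thom--Milnor bound for homotopy types}
We study the following question: if $X\subset\R^n$ is described by polynomials of degree $d$, how many simplices does it take to describe its homotopy type? The dimension $n$ is fixed, and $C,c$ denote positive constants that depend only on $n$ and may change from line to line.

The Betti numbers suggest an answer. For an algebraic set their sum is at most $Cd^n$ \cite{Mil,Tho}, and for a Boolean combination of sign conditions on $s$ polynomials it is at most $C(sd)^n$ \cite{GV}. The complexes obtained by algebraic methods are much larger. Cylindrical decomposition gives a triangulation with $(sd)^{2^{O(n)}}$ simplices \cite{BPR}; see \cite{KS} for hypersurfaces, where tight bounds are obtained for plane curves. Basu and Karisani \cite{BK} ask whether the bound on the Betti numbers is witnessed by a small complex, and construct one of size $(sd)^{n^{O(\ell)}}$ which is correct up to dimension $\ell$. Complexes obtained by sampling \cite{NSW,BCT} have a size that depends on the reach or on a condition number, and these are not controlled by the degree.

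We describe a homotopy type by a pair of complexes, as is customary in persistent homology (see for instance \cite{CO}).

\begin{definition}
A \emph{model} of a space $X$ is a pair of finite simplicial complexes $K\subset L$ for which there are maps
\[
X\xrightarrow{\ \alpha\ }K\xrightarrow{\ \beta\ }X\xrightarrow{\ \gamma\ }L\xrightarrow{\ \delta\ }X
\]
such that $\beta\alpha$ and $\delta\gamma$ are homotopic to the identity, and $\gamma\beta$ is homotopic to the inclusion.
\end{definition}

Thus $X$ is a homotopy retract of $K$, and its homology and homotopy groups are the images of those of $K$ in those of $L$. The pair alone determines the homotopy type. Indeed, if it is also a model of $X'$, with maps $\alpha',\beta',\gamma',\delta'$, then $\beta'\alpha:X\to X'$ has the left homotopy inverse $\delta\gamma'$ and the right homotopy inverse $\beta\alpha'$. Our main result is the following.

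\begin{theorem}\label{thm:main}
Let $X\subset\R^n$ be defined by a Boolean combination of sign conditions on $s\ge1$ polynomials of degree at most $d$, where $d\geq 1$. Then $X$ has a model $K\subset L$ with at most
\[
C\,(sd)^n
\]
simplices, in which every vertex belongs to at most $C$ simplices.
\end{theorem}

Taking a sum of squares, we get the bound $Cd^n$ for every real algebraic set defined by equations of degree at most $d$, singular or not. For the fundamental group, one complex suffices.

\begin{theorem}\label{thm:pi}
For $X$ as in Theorem \ref{thm:main}, the fundamental groups of the components of $X$ have presentations with at most $C(sd)^n$ generators and relations altogether, each relation being of length at most three.
\end{theorem}

Both bounds are of optimal order. For the first, consider the vertices of a cubical grid of side comparable to $sd$; for the second, when $n\ge2$, consider its edges.

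Theorem \ref{thm:main} also controls the part of the homology that Betti numbers miss (see \cite{KV} for earlier bounds on torsion in terms of the degree).

\begin{corollary}\label{cor:torsion}
For $X$ as in Theorem \ref{thm:main} and every covering $\widetilde X\to X$ with $k$ sheets,
\[
\log\big|\mathrm{Tors}\,H_*(\widetilde X;\mathbb Z)\big|\le Ck\,(sd)^n .
\]
\end{corollary}

\begin{remark}
We do not obtain a triangulation of size $O((sd)^n)$, nor a single complex of that size homotopy equivalent to $X$. The proof does not provide an efficient algorithm, and we do not track the dependence of the constants on $n$.
\end{remark}

\subsection{The degree of a smooth hypersurface}
Let $Z$ be a compact smooth hypersurface in the interior of a disk $D\subset\R^n$. Lerario and Stecconi \cite{LS} define $\deg_{\mathrm{iso}}(Z,D)$ as the least degree of a polynomial whose zero set in $D$ is isotopic to $Z$, and they bound it from above in terms of the reach $\rho(Z)$. The classical bound from below comes from the Betti numbers. We can now replace these by the least number $\mathfrak s(Z)$ of simplices in a model of $Z$.

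\begin{corollary}\label{cor:degree}
Every compact smooth hypersurface $Z\subset\mathrm{int}(D)$ satisfies
\[
\deg_{\mathrm{iso}}(Z,D)\ge c\,\mathfrak s(Z)^{1/n}.
\]
\end{corollary}

Unlike a bound on the Betti numbers, a bound on $\mathfrak s(Z)$ leaves only finitely many homotopy types. On the metric side, the nerve of a cover by balls gives $\mathfrak s(Z)=O(\rho(Z)^{-n})$ for fixed $D$, see \cite{NSW,LS}. Hence a hypersurface of degree $d$ obeys the same estimate as a hypersurface of reach $1/d$, however badly conditioned its equation is.

\subsection{Cutting into null-homotopic pieces}
We say that $A$ is \emph{null-homotopic in} $B$ if $A\subset B$ and the inclusion is homotopic to a constant. A \emph{density} on a manifold is an absolutely continuous probability measure. The geometric content of the paper is the next statement.

\begin{theorem}\label{thm:cut}
Let $P$ be a nonzero polynomial of degree at most $d$, where $d\geq1$, and let $\nu$ be a density on $\R^n$. There is a nonzero polynomial $Q$ of degree at most $Cd$ such that the components of $\R^n\setminus Z(Q)$ which are null-homotopic in $\R^n\setminus Z(P)$ have total $\nu$-measure at least $c$.
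\end{theorem}

To contract a set, we slide it along a family of curves onto a hypersurface and continue by induction on the dimension, as in vertical decompositions \cite{CEGS}. This motion is discontinuous along the shadows of certain subvarieties. The shadows have large degree, and cutting along them is what makes the classical constructions expensive. We never cut along them. Instead we choose a projective embedding in which $\nu$ is evenly spread, and slide along the fibers of a random linear projection. Only short segments of these fibers are used, and Stokes' theorem shows that the corresponding part of a shadow has small volume. It therefore misses most balls of a finer embedding, and those balls can be isolated by a polynomial of degree $O(d)$.

Several ingredients are borrowed. The embeddings are a variant of balanced embeddings \cite{BLY,Zha} and of Forster's isotropic position \cite{For}. We isolate balls by the barrier method of \cite{NS,GW}. To pass from Theorem \ref{thm:cut} to Theorem \ref{thm:main} we use polynomial partitioning \cite{GK}, the fixed point argument of \cite{Bro}, and the local contractibility argument of \cite{Pet}.

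\section{Preliminaries}
\subsection{Volumes of analytic sets}
We write $\PP^M$ for complex projective space, with the distance $\arccos|\langle z,z'\rangle|$ between unit vectors. The ball $B(z,r)$ is given by $|w|<\tan r$ in the affine chart $\{z+w: w\perp z\}$. For a holomorphic map $G$ to $\PP^M$ we denote by $\omega_G=dd^c\log\|G\|$, $\dist_G$ and $B_G(x,r)$ the pulled back form, distance and balls. Maps to Grassmannians are treated through their Pl\"ucker coordinates. Note that $\omega_{G\otimes G'}=\omega_G+\omega_{G'}$ and $\dist_{G\otimes G'}\ge\dist_G$.

Let $A$ be a closed analytic subset of $B(z,r')$ of pure dimension $l$, with $z\in A$ and $r\le r'\le\pi/3$. By the Lelong--Jensen formula \cite[Chapter III]{Dem},
\begin{equation}\label{eq:lelong}
c_l\,r^{2l}\le\vol(A\cap B(z,r))\le C_l\,(r/r')^{2l}\vol(A),
\end{equation}
and every plurisubharmonic function $u\ge0$ satisfies
\begin{equation}\label{eq:mean}
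u(z)\le C_l\,r^{-2l}\int_{A\cap B(z,r)}u\,d\mathrm{vol}.
\end{equation}
The constants do not depend on $M$. Neither do those in the Chern--Levine--Nirenberg inequality for concentric balls, since its proof uses only radial cutoff functions.

We also use the following facts on compact K\"ahler manifolds \cite{GZ}. Products of closed positive $(1,1)$-currents with continuous potentials are locally defined, and their total mass is cohomological. If $u,w$ are continuous $\theta$-plurisubharmonic functions in dimension $j$, the comparison principle gives $\int_{\{u<w\}}(\theta+dd^cw)^j\le\int_{\{u<w\}}(\theta+dd^cu)^j$.

\subsection{Linear systems on complete intersections}
In the rest of this section $Y\subset\PP^n$ is a smooth complete intersection of dimension $j\ge1$, defined by real forms of degree at most $d$. We allow $Y=\PP^n$. A \emph{real embedding of degree $m$} is an embedding of $Y$ given by real forms of degree $m$.

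Fix $m\ge2(n+1)^2d$, and put
\[
H=\mathcal O_Y(m),\qquad N=H^j=m^j\deg Y,\qquad h=h^0(Y,H).
\]
Every section of $\mathcal O_Y(t)$ is the restriction of a form. If the $d_i$ are the degrees of the equations, the Hilbert series of $Y$ is $\prod_i(1+x+\dots+x^{d_i-1})/(1-x)^{j+1}$, and therefore $cN\le h\le CN$.

\begin{lemma}\label{lem:base}
Let $W\subset H^0(Y,H)$ be a nonzero subspace, and let $M$ be its moving part on a resolution $\widetilde Y\to Y$ of its base ideal. Then $H^j-M^j\le C\codim W$.
\end{lemma}
\begin{proof}
For $0\le b\le j$ put
\[
\chi(b)=h^0\big(\widetilde Y,K_{\widetilde Y}+(b+1)H\big)-h^0\big(\widetilde Y,K_{\widetilde Y}+H+bM\big).
\]
By Kawamata--Viehweg vanishing \cite[Theorem 4.3.1]{Laz}, both terms are Euler characteristics. By Riemann--Roch, the $j$-th finite difference of $\chi$ is then $H^j-M^j$. Since $\chi(0)=0$, it suffices to prove $0\le\chi(b)\le C\codim W$ for $1\le b\le j$.

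Write $K_Y=\mathcal O_Y(\kappa)$, so that $-n-1\le\kappa\le m$, and let $t=\kappa+(b+1)m$. Let $I$ be the ideal generated by the forms of degree $m$ whose restrictions lie in $W$. The first space above consists of the restrictions of forms of degree $t$. The second is a subspace containing the restrictions of forms in $I^b$. Writing $h_J$ for the Hilbert function of the quotient by an ideal $J$, we get $0\le\chi(b)\le h_{I^b}(t)$, while $h_I(m)=\codim W$.

Fix a monomial order. If $z^\alpha$ is a standard monomial for $I^b$, then $z^{\lfloor\alpha/b\rfloor}$ is standard for $I$. This assignment is at most $b^{n+1}$-to-one, and the degree of the new monomial lies in $[t/b-n-1,t/b]\subset[m,3m]$. Finally, the proportion of standard monomials does not increase with the degree. Indeed, dividing a uniformly random monomial by a variable, chosen with probability proportional to its exponent, gives a uniformly random monomial, and divisors of standard monomials are standard. Thus $h_I(l)\le3^nh_I(m)$ for $m\le l\le3m$, and the lemma follows.
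\end{proof}

\subsection{Spreading a measure}
We say that a map $G$ \emph{spreads} a probability measure $\mu$ on $Y$ \emph{at level} $N$ if
\[
\mu\{x:\dist_G(x,y)\le\pi/3\}\le C/N\qquad\text{for all }y\in Y.
\]
In the next lemma, one of the measures to be spread depends on the embedding itself.

\begin{lemma}\label{lem:spread}
Let $\nu$ be a density on $Y(\R)$ and let $\omega$ be a K\"ahler form in $c_1(H)$. There is a real embedding $F$ of degree $m$ which spreads both $\nu$ and $(\omega_F+\omega)^j/(2^jN)$ at level $N$.
\end{lemma}
\begin{proof}
Fix a real basis $F_0$ of $H^0(Y,H)$. For a real symmetric matrix $T$ put $F=e^{-T}F_0$ and
\[
\mu_T=(1-a)\nu+a\,\frac{(\omega_F+\omega)^j}{2^jN},\qquad
\mathcal M(T)=\mathrm{Re}\int\frac{FF^*}{\|F\|^2}\,d\mu_T,
\]
where $a=a(n)\in(0,1/2)$ will be chosen below. Suppose that $\mathcal M(T)=\mathrm{Id}/h$. Then $\int|\langle F,z\rangle|^2\|F\|^{-2}d\mu_T\le2/h$ for every complex unit vector $z$, and Markov's inequality proves the lemma. By Brouwer's theorem, such a $T$ exists if $\mathrm{tr}\big((\mathcal M(T)-\mathrm{Id}/h)T\big)<0$ for all traceless $T$ of large norm.

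This expression is unchanged when a scalar is added to $T$. So let $T$ have eigenvalues $0=t_1\le\dots\le t_h$, with mean $\bar t$. We must show that $\mathrm{tr}(\mathcal M(T)T)<\bar t$ when $t_h$ is large. Below, $o(t_h)$ refers to $t_h\to\infty$ with all data other than $T$ fixed.

In an orthonormal eigenbasis we have $F_0=(s_i)$ and $F=(e^{-t_i}s_i)$. Put $\varphi=\log(\|F\|/\|F_0\|)\in[-t_h,0]$ and $p_i=|F_i|^2/\|F\|^2$. Then $t_i\le-\varphi-\frac12\log p_i$, whence
\begin{equation}\label{eq:entropy}
\mathrm{tr}(\mathcal M(T)T)=\int\sum_ip_it_i\,d\mu_T\le\int(-\varphi)\,d\mu_T+\tfrac12\log h.
\end{equation}
We have $\varphi\ge\log(|s_1|/\|F_0\|)$, the section $s_1$ ranges over a compact sphere, and $\nu$ gives no mass to hypersurfaces. Hence $\nu\{\varphi<-t\}\to0$ as $t\to\infty$, uniformly in $T$, and $\int(-\varphi)d\nu=o(t_h)$.

For the other part of $\mu_T$, write $\MA(u)=(\omega_{F_0}+\omega+dd^cu)^j$. Given $t>0$, let $W=W_t$ be spanned by the $s_i$ with $t_i\le t$, and set
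\[
u_W=\tfrac12\log\Big(\sum_{t_i\le t}|s_i|^2/\|F_0\|^2\Big),\qquad w=\frac{\varphi-t}{2}.
\]
The function $u_W$ depends only on $W$, and $u_W\le\varphi+t$. Therefore
\[
\{\varphi<-3t\}\subset\{u_W<w\}\subset\{u_W<-t/2\}.
\]
Also $\MA(\varphi)\le2^j\MA(w)$. The comparison principle, applied to $w$ and $\max(u_W,-R)$ with $R$ large, gives
\[
\int_{\{\varphi<-3t\}}\MA(\varphi)\le2^j\Big(2^jN-\int_{\{u_W>-t/2\}}\MA(u_W)\Big).
\]
For fixed $W$, as $t\to\infty$ the last integral increases to $(H+M)^j\ge2^jM^j$, which is at least $2^jN-C\codim W$ by Lemma \ref{lem:base}. For fixed $t$, it is lower semicontinuous in $W$. By compactness of the Grassmannians, the right hand side is at most $C\codim W+\e(t)$, where $\e(t)\to0$ independently of $W$. Since $\int_0^\infty\codim W_t\,dt=h\bar t$, integration over $0\le t\le t_h$ yields
\[
\int(-\varphi)\MA(\varphi)\le CN\bar t+o(t_h).
\]
For $a$ small, \eqref{eq:entropy} is thus at most $\bar t/2+o(t_h)$. As $t_h\le h\bar t$, this is less than $\bar t$ for large $t_h$.
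\end{proof}

\subsection{Isolating balls by a polynomial}
\begin{lemma}\label{lem:barrier}
Let $G$ be a real embedding of $Y$ of degree at most $Cm$ which spreads a density $\nu$ at level $N$. Let $S\subset Y(\R)$ be measurable, with $\nu(S)\ge a>0$. There is $S_0\subset S$ with $\nu(S_0)\ge a/2$ such that the following hold for all $0<\delta\le\delta_0(n,a)$.
\begin{enumerate}
\item Let $x\in S_0$, and let $\ell$ be a random linear function on the affine chart centered at $G(x)$, with $\Ex|\ell(w)|^2\le C|w|^2$. Then $\Ex\sup_{B_G(x,2\delta)}|\ell|^2\le C\delta^2/a$.
\item There is a real form $Q_0$ of degree $2\deg G$ such that the points $x\in S_0\setminus Z(Q_0)$ whose component in $Y(\R)\setminus Z(Q_0)$ lies in $B_G(x,\delta)$ have measure at least $c(n,a,\delta)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The volume of $G(Y)$ is at most $CN$, so Fubini's theorem gives $\int\vol B_G(x,\pi/3)\,d\nu(x)\le C$. Let $S_0$ consist of the $x\in S$ for which this ball has volume at most $2C/a$. By \eqref{eq:mean}, the supremum in (1) is at most $C\delta^{-2j}\int_{B_G(x,3\delta)}|\ell|^2$. Taking expectations and using \eqref{eq:lelong} proves (1).

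For (2), let $\xi$ be a standard real Gaussian linear form. Choose $A>0$ with $(A+2)^2<A^2(1+\tan^2\delta)$, and set $Q_0=\xi(G)^2-A^2\sum_iG_i^2$. In the chart centered at $G(x)$, the sign of $Q_0$ at a real point is that of
\[
(\xi_0+\ell(w))^2-A^2(1+|w|^2),
\]
where $\xi_0$ is a standard Gaussian variable independent of $\ell$. For $x\in S_0$, part (1) shows that with probability at least $c(\delta)$ we have both $A<\xi_0<A+1$ and $|\ell|\le1$ on $B_G(x,2\delta)$. Then $Q_0$ is positive at $x$ and negative at the real points at distance $\delta$ from $x$. Integrating over $x\in S_0$, we find a suitable $\xi$.
\end{proof}

\section{Cutting along hypersurfaces of small degree}
We prove Theorem \ref{thm:cut} in a form suited to induction.

\begin{proposition}\label{prop:cut}
Let $Y\subset\PP^n$ be a smooth complete intersection of dimension $j\ge1$, defined by real forms of degree at most $d$. Let $P$ be a real form of degree at most $d$ that does not vanish identically on $Y$, and let $\nu$ be a density on $Y(\R)$. There is a real form $Q$ of degree at most $Cd$ such that the components of $Y(\R)\setminus Z(Q)$ which are null-homotopic in $Y(\R)\setminus Z(P)$ have total measure at least $c$.
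\end{proposition}

If $j=1$, then $Y(\R)$ has at most $Cd\deg Y$ components by Harnack's inequality. Some form of degree $Cd$, nonzero on $Y$, vanishes at a point of each of them. Its product with $P$ cuts $Y(\R)$ into arcs, as required. From now on $j\ge2$, and we assume the proposition in dimension $j-1$.

\subsection{Sliding onto a hypersurface}\label{sec:slide}
Put $m=2(n+1)^2d$ and $N=m^j\deg Y$. Let $k$ be a large integer, to be fixed in Section \ref{sec:proofcut}. \emph{Until then all constants are independent of $k$.} Applying Lemma \ref{lem:spread} twice, we choose, in this order:
\begin{itemize}
\item a real embedding $E$ of degree $km$ which spreads $\nu$ at level $k^jN$;
\item a real embedding $F$ of degree $m$ which spreads $\nu$ and $(\omega_F+\omega_E/k)^j/(2^jN)$ at level $N$.
\end{itemize}
Write $p(x,y)=\cos^2\dist_F(x,y)$. The choice of $F$ gives
\begin{equation}\label{eq:mixed}
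\int_{\{x:\,p(x,y)\ge1/4\}}\omega_F^{j-a}\wedge\omega_E^a\le Ck^a\qquad(y\in Y,\ 0\le a\le j).
\end{equation}

Consider the embedding $\iota=(F^TF,FF^T)$, with values in $\CC\oplus\mathrm{Sym}^2\CC^h$, where matrices carry the Frobenius norm. Let $g_0$ be the first coordinate of this space, and let $\widehat T_y$ be the tangent space at $\iota(y)$ to the cone over $\iota(Y)$. We have $\|F\|^2\le\|\iota\|\le\sqrt2\|F\|^2$ and $\omega_\iota\le C\omega_F$. At real points $|g_0(\iota)|=\|\iota\|/\sqrt2$. The matrix component of a vector in $\widehat T_y$ has the form $F(y)v^T+vF(y)^T$, so it is orthogonal to $\mathrm{Sym}^2(F(y)^\perp)$. Projecting $\iota(x)$ to the latter space, we find
\begin{equation}\label{eq:angle}
\sin\angle\big(\iota(x),\widehat T_y\big)\ge(1-p(x,y))/\sqrt2 .
\end{equation}

Let $g_1,\dots,g_j$ be independent standard real Gaussian linear forms, and define smooth functions $f_i=g_i(\iota)/g_0(\iota)$ on $Y(\R)$. Call a subset of $Y(\R)$ \emph{regular} if $df_1\wedge\dots\wedge df_j$ has no zero on it.

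\begin{lemma}\label{lem:floor}
There are a real form $Q_1$ of even degree at most $Cd$, with $Z(Q_1)$ transverse to $Y$, and a union $\Omega$ of components of $Y(\R)\cap\{Q_1\ge0\}$, neither depending on the $g_i$, such that:
\begin{enumerate}
\item $\Omega\cap Z(P)=\emptyset$ and $\nu(\Omega)\ge c$;
\item each component of $\Omega$ has $\dist_F$-diameter at most $\pi/6$, and is regular with probability at least $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gauss map $\Gamma:y\mapsto\widehat T_y$ is given by sections of $K_Y\otimes\mathcal O(2m(j+1))$, hence by real forms of degree at most $Cm$. We apply Lemma \ref{lem:barrier} to $G=F\otimes\Gamma$ and $S=Y(\R)$.

The zeros of $df_1\wedge\dots\wedge df_j$ are those of $(g_0\wedge\dots\wedge g_j)(\Gamma)$. In the chart centered at $G(x)$, with $x\in S_0$, this is a nonzero multiple of $J+\ell(w)$, where $\ell$ is as in Lemma \ref{lem:barrier}(1). Here $J$ is a standard Gaussian $j\times j$ determinant times $\|g_0|_{\widehat T_x}\|\ge1/\sqrt2$. For a small $\delta=\delta(n)\le\pi/12$, the real part of $B_G(x,\delta)$ is therefore regular with probability at least $1/2$.

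Take $Q_0$ from Lemma \ref{lem:barrier}(2), and let $U$ be the union of the components that it provides. Let $Q_1$ be a small generic perturbation of $(PQ_0)^2-\e(\sum z_i^2)^{\deg(PQ_0)}$, and put $\Omega=U\cap\{Q_1\ge0\}$. For small $\e>0$, all the requirements are met.
\end{proof}

Let $Y'=Y\cap Z(Q_1)$. Then $\Omega$ is a compact manifold whose boundary is a union of components of $Y'(\R)$. On a regular component of $\Omega$, consider the vector field along which $f'=(f_1,\dots,f_{j-1})$ is constant and $f_j$ decreases at unit speed. By compactness, the trajectory of an interior point $x$ reaches $\partial\Omega$. Let $e(x)$ be the first point where it does so.

The trajectory is tangent to $\partial\Omega$ at $e(x)$ only if $f'(x)$ is a critical value of $f'|_{\partial\Omega}$. By Sard's theorem, almost every $x$ therefore lands transversely, and near such a point $e$ is a smooth submersion. Choose $x$ with law $\nu$, independently of the $g_i$. With probability at least $c$ it lies in a regular component and lands transversely. Conditioned on this event, the law of $e(x)$ is a density $\nu'$ on $Y'(\R)$.

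Apply the inductive hypothesis to $Y'$, the constant form $1$, and $\nu'$. Modifying the resulting form as in the last step of Lemma \ref{lem:floor}, we obtain a smooth hypersurface section $Y''\subset Y'$, cut by a real form of degree at most $Cd$, with the following property. Let $\mathcal G(x)$ be the event that $x$ is interior to a regular component of $\Omega$ and lands transversely in a component of $Y'(\R)\setminus Y''$ which is null-homotopic in $Y'(\R)$, and hence in $\partial\Omega$. Then
\begin{equation}\label{eq:good}
\int\Prob(\mathcal G(x))\,d\nu(x)\ge c .
\end{equation}
Since $\nu'$ is an average over the $g_i$, the variety $Y''$ is not random.

\subsection{The shadows}
The sliding can fail in two ways: by landing on $Y''$, or by landing tangentially. We treat them together. Let $\Sigma_1=Y''$, and let $\Sigma_2$ be the variety of tangent directions of $Y'$. A point $\sigma\in\Sigma_r$ has a base point $y=y(\sigma)$, and determines an $r$-dimensional subspace $\Lambda(\sigma)\subset\widehat T_y$. For $r=1$ this is the line spanned by $\iota(y)$, and for $r=2$ it is the cone over the tangent line. For $x\ne y$ put
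\[
\Pi(x,\sigma)=\CC\,\iota(x)+\Lambda(\sigma),
\]
which has dimension $r+1$ by \eqref{eq:angle}.

A real pair $(x,\sigma)$ with $0<\dist_F(x,y)\le\pi/6$ is \emph{bad} if $g_1,\dots,g_{j-1}$ vanish on $\Pi(x,\sigma)\cap\ker g_0$. The \emph{shadow} is the random set of those $x$ which occur in a bad pair, for $r=1$ or $r=2$. Since $f'(x)=f'(e(x))$, every interior point of a regular component that lands on $Y''$, or lands tangentially, belongs to the shadow.

\begin{proposition}\label{prop:shadow}
There is a function $\e_n(k)$, tending to $0$ as $k\to\infty$, such that
\[
\int\Prob\big(\text{the shadow meets }B_E(x,\pi/6)\big)\,d\nu(x)\le\e_n(k).
\]
\end{proposition}

The proof occupies the rest of this subsection. Fix $r\in\{1,2\}$, and write $\Sigma=\Sigma_r$ and $q=r(j-1)$, so that $\dim\Sigma=q-1$. On $Y\times\Sigma$ put
\[
\varpi=\omega_F(x)+\omega_F(y)+\omega_\Lambda,\qquad\theta=\varpi+\omega_\Pi,\qquad\eta=\theta+\omega_E(x).
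\]
The last two forms are defined off $\{x=y\}$, and this set is omitted from their integrals. We have
\begin{equation}\label{eq:sigma}
\int_\Sigma(\omega_F+\omega_\Lambda)^{q-1}\le CN .
\end{equation}
Indeed, for $r=1$ the integral equals $(3m)^{j-2}\deg Y''$. For $r=2$ the integrand is the top power of $5m\zeta+c_1(\mathcal O_\Sigma(1))$, where $\zeta$ is the hyperplane class. The $i$-th Segre class of $TY'$ is $O(d^i)\zeta^i$, so the integral is at most $Cm^{j-1}\deg Y'$.

\begin{lemma}\label{lem:stokes}
For $0\le a\le j$ and $b=j+q-1-a$ we have $\displaystyle\int_{\{p>1/2\}}\theta^{b}\wedge\omega_E(x)^a\le Ck^aN$.
\end{lemma}
\begin{proof}
Let $u=\log\sin\angle(\iota(x),\Lambda(\sigma))$. Then $\omega_\Pi=\omega_\iota(x)+\omega_\Lambda+dd^cu$, and \eqref{eq:angle} gives $\log((1-p)/\sqrt2)\le u\le0$. The function $\tilde u=u+8(p-\frac14)$ is thus nonpositive where $p\le1/4$ and positive where $p=1/2$. For $t>0$ define
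\[
\phi=\max(\tilde u,0)\ \text{ on }\{p\le1/2\},\qquad\phi=\max(\tilde u,-t)\ \text{ on }\{p\ge1/2\}.
\]
This function is continuous and equals $\tilde u$ near $\{p=1/2\}$. Moreover $dd^cp\ge-C\varpi$. For a large constant $A=A(n)$, the current $\Theta=A\varpi+dd^c\phi$ is therefore positive, and $\Theta\ge\theta$ on $\{p>1/2,\ u>-t\}$.

The measures $\Theta^b\wedge\omega_E^a$ and $(A\varpi)^b\wedge\omega_E^a$ have the same total mass, and they coincide on $\{p<1/4\}$. Hence
\[
\int_{\{p>1/2,\ u>-t\}}\theta^b\wedge\omega_E^a\le\int_{\{p\ge1/4\}}(A\varpi)^b\wedge\omega_E^a\le Ck^aN,
\]
where we integrated first in $x$ using \eqref{eq:mixed}, and then in $\sigma$ using \eqref{eq:sigma}. Now let $t\to\infty$.
\end{proof}

Let $\cA$ be the closure of the image of the map $E(x)\otimes F(x)\otimes F(y)\otimes\Lambda\otimes\Pi$. It is a projective variety of pure dimension $j+q-1$, birational to $Y\times\Sigma$, with Fubini--Study form $\eta$. Each of the five factors extends to a $1$-Lipschitz map on $\cA$. For $x_0\in Y(\R)$ put
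\[
\cA(x_0)=\{\dist_E(x,x_0)<\pi/3,\ p>1/2\}\subset\cA,
\]
\[
V(x_0)=\int_{\cA(x_0)}\eta^{j+q-1},\qquad V'(x_0)=\int_{\cA(x_0)}\theta^q\wedge\eta^{j-1}.
\]
The second integrand contains at most $j-1$ factors $\omega_E$. Since $E$ spreads $\nu$ at level $k^jN$, Lemma \ref{lem:stokes} and Fubini's theorem give
\begin{equation}\label{eq:average}
\int V\,d\nu\le C,\qquad\int V'\,d\nu\le C/k .
\end{equation}
It remains to convert these complex volumes into a real probability.

\begin{lemma}\label{lem:real}
For $0<t\le1$, the probability that there is a bad pair $(x,\sigma)\in B_E(x_0,\pi/6)\times\Sigma$ is at most $CV(t^{-q}V'+tV^2)$, where $V=V(x_0)$ and $V'=V'(x_0)$.
\end{lemma}
\begin{proof}
Fix a small constant $r_0\le1/100$. By \eqref{eq:lelong}, the real pairs with $x\in B_E(x_0,\pi/6)$ and $0<\dist_F(x,y)\le\pi/6$ are covered by at most $CV$ balls of radius $r_0$ centered at such pairs. Let $z$ be one of the centers, and put $B_i=\cA\cap B(z,ir_0)$. Then $B_4\subset\cA(x_0)$, and in particular $V\ge c$. We bound the probability that $B_1$ contains a bad pair.

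The norm of $g_0$ on $\Pi(z)$ is at least $1/\sqrt2$. So, for $r_0$ small, the space $\Pi\cap\ker g_0$ is throughout $B_4$ the graph of a linear map $A$ from the real space $\Pi_0=\Pi(z)\cap\ker g_0$ to $\Pi_0^\perp$. The map $A$ varies holomorphically, with $\|A\|\le1$ and $\|dA\|^2\le C\theta$. Let $g'\in\R^q$ and $g''$ be the restrictions of $(g_1,\dots,g_{j-1})$ to $\Pi_0$ and $\Pi_0^\perp$; they are independent. A bad pair solves $\Psi=g'$, where
\[
\Psi=-g''A:B_4\to\CC^q .
\]
Given $g''$, the probability in question is thus at most $C\,\mathrm{Leb}(\R^q\cap\Psi(B_1))$.

For $\zeta\in\CC$ let $\psi_t(\zeta)=((\mathrm{Im}\,\zeta)^2+t^2)^{1/2}$, and let $\lambda_t=\bigwedge_{i=1}^qdd^c\psi_t(\zeta_i)$. This is a smooth positive measure on $\CC^q$, with density at most $Ct^{-q}$. As $t\to0$ it converges weakly to a constant multiple of Lebesgue measure on $\R^q$. Take a radial cutoff $\chi$ which equals $1$ on $B_2$ and is supported in $B_{5/2}$, and set
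\[
I(t)=\int_\cA\chi\,\Psi^*\lambda_t\wedge\eta^{j-1}.
\]
For almost every $\zeta\in\Psi(B_1)$ the fiber of $\Psi$ has pure dimension $j-1$, and by \eqref{eq:lelong} it has volume at least $c$ in $B_2$. Hence $I(t)\ge c\lambda_t(\Psi(B_1))$.

Stratify $B_1$ by complex manifolds on which $\Psi$ has constant rank. This shows that $\Psi(B_1)$ is the union of an open set and of countably many complex submanifolds of positive codimension. The latter meet $\R^q$ in a null set, and so
\begin{equation}\label{eq:leb}
\mathrm{Leb}(\R^q\cap\Psi(B_1))\le C\liminf_{t'\to0}I(t').
\end{equation}

For $t'<t$ we have $|\psi_{t'}-\psi_t|\le t$. Replace the factors of $\lambda_{t'}$ by those of $\lambda_t$ one at a time, and move $dd^c$ onto $\chi$. The Chern--Levine--Nirenberg inequality then gives
\[
|I(t')-I(t)|\le Ct\,\big(1+\sup\nolimits_{B_3}|\Psi|\big)^{q-1}V .
\]
Since $\Ex|\Psi|^q\le C$ at each point, \eqref{eq:mean} gives $\Ex\sup_{B_3}|\Psi|^q\le CV$. So the right hand side has expectation at most $CtV^2$. Finally, $\|dA\|^2\le C\theta$ implies $\Ex|\det(d\Psi(v_1),\dots,d\Psi(v_q))|^2\le C$ for all tangent vectors $v_i$ of $\theta$-length at most one. Hence $\Ex I(t)\le Ct^{-q}V'$. Inserting these two bounds in \eqref{eq:leb} and summing over the centers proves the lemma.
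\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Let $\e>0$. By \eqref{eq:average}, outside a set of measure $\e$ we have $V\le C/\e$ and $V'\le C/(k\e)$, for both values of $r$. Choosing first $t$ small and then $k$ large, in terms of $n$ and $\e$ only, makes the bound of Lemma \ref{lem:real} less than $\e$ there.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cut}}\label{sec:proofcut}
We first complete the inductive step of Proposition \ref{prop:cut}. Let $S$ be the set of $x$ for which, with positive probability, $\mathcal G(x)$ holds and the shadow misses $B_E(x,\pi/6)$. By \eqref{eq:good} and Proposition \ref{prop:shadow}, we can fix $k=k(n)$ so that $\nu(S)\ge c$.

Let $x\in S$, and fix such a choice of the $g_i$. Let $U$ be a connected subset of $B_E(x,\pi/6)\cap Y(\R)\setminus Y'$ containing $x$. It lies in the interior of the same regular component of $\Omega$ as $x$. Since it misses the shadow, all its points land transversely and outside $Y''$. So the landing time is continuous on $U$, and the flow deforms $U$, within $\Omega$, into the component of $Y'(\R)\setminus Y''$ containing $e(x)$. That component is null-homotopic in $\partial\Omega$. Hence $U$ is null-homotopic in $\Omega\subset Y(\R)\setminus Z(P)$.

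Now apply Lemma \ref{lem:barrier}(2) to $E$ and $S$, with $km$ in place of $m$ and with $\delta=\delta(n)\le\pi/6$. The product of the resulting form with $Q_1$ has degree at most $2km+Cd$, and it satisfies Proposition \ref{prop:cut}.

Theorem \ref{thm:cut} is the case $Y=\PP^n$, applied to the homogenization of $P$ multiplied by the equation of the hyperplane at infinity. \qed

\section{Simplicial models}
\subsection{Thickening the set}
Let $X$ be as in Theorem \ref{thm:main}. By \cite[Theorem 1.10]{GV}, it is homotopy equivalent to a set obtained by unions and intersections from at most $Cs$ inequalities $p_i\ge0$ of degree at most $\max(d,2)$, the last operation being the intersection with a ball. We replace $X$ by this set.

Choose generic numbers $a_i>0$. Replacing each inequality by $p_i\ge-ta_i$ gives the sublevel set $\{f\le t\}$ of a proper continuous semialgebraic function $f$. By Hardt's triviality theorem \cite{BPR}, for small $t>0$ the inclusions
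\[
X\subset X_1=\{f\le t\}\subset X_2=\{f\le3t\}\subset X_3=\{f\le5t\}
\]
are homotopy equivalences. By Sard's theorem, we may assume that the real hypersurfaces $\{p_i=-ta_i\}$ are smooth and mutually transverse. The polynomial
\[
P_0=\prod_i(p_i+2ta_i)(p_i+4ta_i)
\]
vanishes on $\{f=2t\}\cup\{f=4t\}$, and its degree is at most $d_0=Csd$.

Fix $\tau>0$ so small that translations of length at most $\tau$ change $f$ by less than $t$ on $X_3$. Let $v\in\R^n$ be a random vector with density proportional to $e^{-|v|/\tau}$. The number $c_0=\Prob(|v|\le\tau)$ depends only on $n$.

A \emph{law of degree $m$} is a probability measure $\mu$ on the projective space of real polynomials of degree at most $m$. If $Q$ has law $\mu$ and is independent of $v$, we define the \emph{size} of a compact set $A\subset\R^n$ by
\[
\mu[A]=\Prob\big(A+v\text{ meets }Z(P_0Q)\big).
\]
It is monotone and subadditive in $A$, and upper semicontinuous in $\mu$. The sizes of balls shrinking to a point tend to zero. We also have
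\begin{equation}\label{eq:shift}
\mu[A+u]\le3\mu[A]\qquad\text{for }|u|\le\tau .
\end{equation}
Finally, the choice of $\tau$ shows that for $A$ connected and $i=1,2$,
\begin{equation}\label{eq:stay}
\mu[A]<c_0\ \text{ and }\ A\cap X_i\ne\emptyset\quad\Longrightarrow\quad A\subset X_{i+1}.
\end{equation}

\subsection{Small sets}
\begin{lemma}\label{lem:step}
There is $c_1=c_1(n)\in(0,c_0/2)$ with the following property. Let $\e>0$, and let $\mu$ be a law of degree $m\ge d_0$. Call a component $U$ of the complement of a hypersurface \emph{marked} if it is null-homotopic in a compact connected set $B_U$ with $\mu[B_U]<\e$. Then there is a finitely supported law $\mu'$ of degree $C(n,\e)m$ such that, for $Q$ with law $\mu'$ and every $x\in X_2$,
\begin{equation}\label{eq:marked}
\Prob\big(|v|\le\tau\text{ and }x+v\text{ lies in a marked component of }\R^n\setminus Z(Q)\big)>c_1 .
\end{equation}
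\end{lemma}
\begin{proof}
Let $\nu$ be a density on $\R^n$. We first find one polynomial whose marked components have measure at least $c$, with $c$ independent of $\e$. For $k$ large, Lemma \ref{lem:spread} gives a real embedding $E$ of $\PP^n$, of degree $km$, which spreads $\nu$ at level $(km)^n$.

A complex hypersurface of degree at most $2m$ has volume at most $Cm(km)^{n-1}$ in this embedding. If it meets $B_E(x,\pi/6)$, then by \eqref{eq:lelong} it has volume at least $c$ in $B_E(x,\pi/3)$. So the set of such $x$ has measure at most $C/k$. Apply this to the random hypersurface that defines $\mu[\,\cdot\,]$. For $k=k(n,\e)$, we find a set $S$ with $\nu(S)\ge1/2$ such that, for $x\in S$, all compact subsets of $B_E(x,\pi/6)\cap\R^n$ have size less than $\e$.

Apply Lemma \ref{lem:barrier}(2) to $E$ and $S$, with $\delta=\delta(n)\le\pi/12$, and multiply the resulting polynomial by the equation of a large sphere. We obtain a polynomial $P$ of degree at most $2km+2$. The bounded components of $\R^n\setminus Z(P)$ whose closures have size less than $\e$ have total measure at least $c$. Theorem \ref{thm:cut}, applied to $P$ and to the normalized restriction of $\nu$ to these components, gives the polynomial we wanted.

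For fixed $Q$, the probability in \eqref{eq:marked} is a continuous function of $x$. Given a probability measure $\lambda$ on $X_2$, take for $\nu$ the law of $x+v$, where $x$ has law $\lambda$ and $v$ is conditioned on $|v|\le\tau$. We see that one of these functions has $\lambda$-integral at least $2c_1$, for a suitable $c_1(n)$. By the Hahn--Banach theorem, a finite convex combination of them exceeds $c_1$ everywhere on $X_2$.
\end{proof}

Iterating this lemma gives finer and finer notions of smallness. To bound the number of simplices, we also need the finest of them to be evenly distributed with respect to the coarsest. This requirement is circular, and we meet it with a fixed point argument.

\begin{proposition}\label{prop:small}
Let $r=3n+9$. There are families $\cS_r\subset\dots\subset\cS_1$ of compact connected subsets of $X_3$, and a set $\cN\subset X_2$ with at most $Cd_0^n$ points, such that:
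\begin{enumerate}
\item every connected union of at most $n+3$ members of $\cS_{i+1}$ is null-homotopic in a member of $\cS_i$;
\item every point of $X_2$ is interior to a member of $\cS_r$ which meets $\cN$;
\item for every $x\in X_2$, at most $C$ points of $\cN$ share a member of $\cS_1$ with $x$;
\item every member of $\cS_1$ which meets $X_1$ lies in $X_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\e=c_1/(n+3)$, $m_1=d_0$ and $m_{i+1}=C(n,\e/30)m_i$. Let $\mathcal K$ be the compact convex set of tuples $(\lambda,\mu_1,\dots,\mu_r)$, where $\lambda$ is a probability measure on $X_3$ and $\mu_i$ is a law of degree $m_i$. Let $\lambda_\tau$ be the law of $z-v$, where $z$ has law $\lambda$. Let $\varrho(x,y)$ be the infimum of $\mu_r[A]$ over the compact connected sets $A$ containing $x$ and $y$. This is a continuous pseudometric.

Say that $(\lambda',\mu'_1,\dots,\mu'_r)\in\mathcal K$ \emph{answers} $(\lambda,\mu_1,\dots,\mu_r)$ if:
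\begin{itemize}
\item[(a)] for $\mu'_1$-almost every $Q$, each component of $\R^n\setminus Z(Q)$ has $\lambda_\tau$-measure less than $C_2d_0^{-n}$;
\item[(b)] for $1\le i<r$, the law $\mu'_{i+1}$ satisfies \eqref{eq:marked}, components being marked with respect to $\mu_i$ and $\e/30$;
\item[(c)] each $\varrho$-ball of radius $\e/10$ centered in $X_2$ has $\lambda'_\tau$-measure at least $c_2d_0^{-n}$.
\end{itemize}

For suitable $C_2(n)$ and $c_2(n)$, every tuple has an answer. For (a), take $\mu_1'$ concentrated at one polynomial, given by the polynomial partitioning theorem for densities \cite[Theorem 1.4]{Gut}. For (b), use Lemma \ref{lem:step}.

For (c), apply that lemma to $\mu_r$ and $\e/30$, obtaining a law $\mu'$. The complement of each hypersurface in its support has at most $M=Cd_0^n$ components. In every marked component $U$ which meets $X_3$, choose a point $z_U\in X_3$. Let $\lambda'$ be a probability measure that dominates the $\mu'$-average of $M^{-1}\sum_U\delta_{z_U}$. If $x\in X_2$, $|v|\le\tau$ and $x+v\in U$, then $x$ and $z_U-v$ both lie in $B_U-v$. By \eqref{eq:shift}, their $\varrho$-distance is less than $\e/10$. So the ball in (c) has measure at least $c_1/M$.

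The answer just constructed involves finitely many polynomials and finitely many sets $B_U$. The $\lambda_\tau$-measure of a fixed set is continuous in $\lambda$, and sizes are upper semicontinuous. Hence it also answers all nearby tuples. Moreover, the answers to a given tuple form a convex set. A partition of unity on $\mathcal K$ therefore gives a continuous choice of answer, with values in the convex hull of finitely many tuples. By Brouwer's theorem, some tuple answers itself. Fix such a tuple.

Let $\cS_i$ consist of the compact connected sets $A$ which meet $X_2$ and satisfy $\mu_i[A]<\e$. By \eqref{eq:stay}, they lie in $X_3$ and (4) holds. If $A$ is a union as in (1), then $\mu_{i+1}[A]<c_1$. By (b), applied at a point of $A\cap X_2$, there are $Q$ and $|v|\le\tau$ such that $A+v$ misses $Z(Q)$ and meets a marked component $U$. Then $A+v\subset U$. So $A$ is null-homotopic in $B_U-v$, which belongs to $\cS_i$ by \eqref{eq:shift}. This proves (1), and also the inclusions $\cS_{i+1}\subset\cS_i$.

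Let $\cN$ be a maximal subset of $X_2$ with mutual $\varrho$-distances at least $\e/5$. The open balls of radius $\e/10$ around its points are disjoint, so (c) gives $|\cN|\le Cd_0^n$. Each $x\in X_2$ is joined to $\cN$ by a compact connected set of $\mu_r$-size less than $\e/5$. Adding a small Euclidean ball around $x$ gives (2).

For (3), let $T$ be the union of the $\varrho$-balls of radius $\e/10$ around the points in question. Each $y\in T$ is joined to $x$ by a compact connected set of $\mu_1$-size less than $2\e<c_0/2$. So, for $Q$ with law $\mu_1$, with probability at least $c_0/2$ we have $|v|\le\tau$ and $y+v$ lies in the component of $x+v$ in $\R^n\setminus Z(Q)$. Integrate over $y$, and note that such translations change $\lambda_\tau$ by a factor at most $3$. By (a) we get
\[
\tfrac12c_0\,\lambda_\tau(T)\le3C_2d_0^{-n}.
\]
Together with (c), this proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
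Call a set \emph{$i$-small} if it lies in a member of $\cS_i$, and call two points \emph{$i$-close} if they form an $i$-small set. We use the following extension principle.

\emph{Let $M$ be a finite simplicial complex of dimension at most $n+1$, and let $M_0$ be a subcomplex containing all the vertices. Let $\varphi:M_0\to X_3$ be a map such that $\varphi(\sigma\cap M_0)$ is $i$-small for every simplex $\sigma$, where $i\ge n+2$. Then $\varphi$ extends to $M$ so that each $\varphi(\sigma)$ is $(i-\dim\sigma)$-small.}

This follows by induction on the skeleta. For an $l$-simplex $\sigma$ outside $M_0$, take members of $\cS_{i-l+1}$ containing the images of its $l+1$ facets, and one containing $\varphi(\sigma\cap M_0)$. Their union is connected, and Proposition \ref{prop:small}(1) applies to it.

Let $R_i$ be the complex whose simplices are the sets of at most $n+2$ pairwise $i$-close points of $\cN$. By Proposition \ref{prop:small}, it has at most $Cd_0^n$ vertices, each lying in at most $C$ simplices. The vertex set of a simplex is $(i-1)$-small. So for $i\ge n+3$ there is a map $\varphi_i:R_i\to X_3$ which fixes the vertices and sends simplices to $(i-n-2)$-small sets.

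Triangulate the pair $(X_2,X_1)$ so finely that all simplices are $r$-small. Send each vertex to an $r$-close point of $\cN$. A simplex together with the images of its vertices is then $(r-1)$-small, so we obtain a simplicial map $\gamma:X_2\to R_{r-1}$. Put
\[
K=\gamma(X_1),\qquad L=R_{r-n-4},\qquad\alpha=\gamma|_{X_1},\qquad\beta=\varphi_{r-1}|_K,\qquad\delta=\varphi_{r-n-4}.
\]

Let $i=r-1$ or $i=r-n-4$. For each simplex $\sigma$ of $X_2$, the set $\sigma\cup\varphi_i\gamma(\sigma)$ is $(i-n-3)$-small, and $i-n-3\ge n+2$. Apply the extension principle to $X_2\times[0,1]$, triangulated without new vertices. It gives a homotopy in $X_3$ between the inclusion and $\varphi_i\gamma$. By Proposition \ref{prop:small}(4), the restriction of this homotopy to $X_1$ takes values in $X_2$. We thus have maps
\[
X_1\xrightarrow{\ \alpha\ }K\xrightarrow{\ \beta\ }X_2\xrightarrow{\ \gamma\ }L\xrightarrow{\ \delta\ }X_3
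\]
such that $\beta\alpha$ and $\delta\gamma$ are homotopic to the inclusions.

It remains to compare $\gamma\beta$ with the inclusion $K\subset L$. For a simplex $\sigma$ of $K$, consider the points of $\cN$ that are $(r-1)$-close to some point of $\beta(\sigma)$. Since $\beta(\sigma)$ is $(r-n-3)$-small, any two of them are $(r-n-4)$-close. So the subcomplex $L_\sigma\subset L$ that they span is the $(n+1)$-skeleton of a simplex, and it is $n$-connected. It increases with $\sigma$, and it contains both $\sigma$ and $\gamma\beta(\sigma)$. As $\dim K\le n$, a homotopy between the two maps can be built skeleton by skeleton inside the complexes $L_\sigma$.

The inclusions $X\subset X_1\subset X_2\subset X_3$ are homotopy equivalences, so $K\subset L$ is a model of $X$. \qed

\subsection{Proof of Theorem \ref{thm:pi}}
Apply Lemma \ref{lem:step} with $\e=c_0/3$, $m=d_0$, and $\mu$ concentrated at the constant polynomial. Let $Q$ have the resulting law $\mu'$. Choose a small $\eta>0$ which is a regular value of all the finitely many possible $Q^2$. If $|v|\le\tau$, let $O$ be the set of $x$ such that $x+v$ lies in a marked component and $Q(x+v)^2>\eta$. Otherwise let $O$ be empty.

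By Dini's theorem, for $\eta$ small we still have $\Prob(x\in O)>c_1$ for all $x\in X_1$. By \eqref{eq:shift} and \eqref{eq:stay}, each component of $\overline O\cap X_1$ is null-homotopic in $X_2$, hence in $X_1$.

Let $O_1,O_2,\dots$ be independent copies of $O$, and put
\[
T_k=(X_1\cap\overline{O_k})\setminus(O_1\cup\dots\cup O_{k-1}).
\]
Every point of $X_1$ has a neighborhood which lies in $O$ with positive probability. So, almost surely, finitely many of the compact semialgebraic sets $T_k$ cover $X_1$ and the others are empty.

Form the two-dimensional complex $\mathcal T$ whose vertices, edges and triangles are the components of the sets $T_i$, $T_i\cap T_j$ and $T_i\cap T_j\cap T_k$, for $i<j<k$. The $T_k$ are subcomplexes of a triangulation of $X_1$, and every covering space of $X_1$ is trivial over each of them. Covering spaces of $X_1$ are therefore described by locally constant cocycles on this cover, that is, by covering spaces of $\mathcal T$. Thus the components of $X_1$ and of $\mathcal T$ correspond, and have the same fundamental groups. It suffices to show that the expected number of cells of $\mathcal T$ is at most $Cd_0^n$.

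Almost surely, the hypersurfaces $Z_l=\{x:Q_l(x+v_l)^2=\eta\}$ and $\{p_i=-ta_i\}$ are mutually transverse, and an independent random linear function is Morse on all their intersections. Let $i\le j\le k$. On each component of $T_i\cap T_j\cap T_k$ this function attains a minimum. The minimum is a critical point on the intersection of some of the $\{p_u=-ta_u\}$ with $\bigcap_{l\in I}Z_l$, where $I\subset\{1,\dots,k\}$ and $|I|\le n$. It also lies outside $O_l$ for every $l<k$.

For fixed $I$, there are at most $Cd_0^n$ such critical points by B\'ezout's theorem. They are independent of the sets $O_l$ with $l\notin I$. Each of them that lies in $X_1$ therefore avoids all these sets with $l<k$ with probability at most $(1-c_1)^{k-1-n}$. Summing over $i$, $j$, $I$ and $k$, the expected number of cells is at most
\[
Cd_0^n\sum_{k\ge1}k^{n+2}(1-c_1)^{k-1-n}\le Cd_0^n .
\]
Collapsing a spanning forest of $\mathcal T$ gives the required presentations. \qed

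\subsection{Proof of Corollaries \ref{cor:torsion} and \ref{cor:degree}}
Pull back the covering $\widetilde X$ by $\beta$. We get a covering $\widetilde K$ of $K$, with at most $Ck(sd)^n$ simplices, of which $\widetilde X$ is a homotopy retract. So $H_*(\widetilde X;\mathbb Z)$ is a direct summand of $H_*(\widetilde K;\mathbb Z)$. The order of the torsion of $H_i(\widetilde K;\mathbb Z)$ divides a nonzero minor of a boundary matrix, whose columns have length $\sqrt{i+2}$. Hadamard's inequality gives Corollary \ref{cor:torsion}.

If $Z$ is nonempty and isotopic to the zero set in $D$ of a polynomial of degree $d$, then it is homeomorphic to a set described by two polynomials of degree at most $2d$. Theorem \ref{thm:main} gives $\mathfrak s(Z)\le Cd^n$, which is Corollary \ref{cor:degree}. \qed

\end{document}
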